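\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bA}{\mathbf A}
\newcommand{\bF}{\mathbf F}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\sK}{\mathsf K}
\newcommand{\Kb}{{\overline K}}
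\newcommand{\kb}{{\overline k}}
\newcommand{\Acr}{A_{\mathrm{crys}}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\U}{U}

\title{Fontaine--Messing comparison via negative normal bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a torsion comparison theorem between de Rham and \'etale cohomology with no hypothesis on the singularities of the reduction. Let $X$ be smooth of relative dimension $n$ over $W(k)$, and let $Z\subset X$ be a closed subscheme, proper over $W(k)$, with ample conormal sheaf. In degrees $i<\min(n,p-1)$, the de Rham cohomology of $X/p^r$ with supports in $Z$ is a Fontaine--Laffaille module. Its Galois representation is the \'etale cohomology of the generic fiber of $X$ with supports in that of $Z$. We apply this to compact unitary Shimura varieties of signature $(d,1)$ with arbitrarily deep level at $p$. For instance, at level $\Gamma_1(p^m)$ the cohomology with $\bZ/p^r$-coefficients is Fontaine--Laffaille in degrees $j\le\min(d-2,p-4)$, for all $m$ and $r$.
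\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be a perfect field of characteristic $p>2$, and put $W=W(k)$ and $K=W[1/p]$. A lift of a smooth $k$-variety to $W/p^2$ splits its de Rham complex in degrees less than $p$ \cite{DI}. This is the case of constant coefficients of the Cartier transform of Ogus and Vologodsky \cite{OV}. For a proper variety the splitting makes de Rham cohomology a Fontaine--Laffaille module, and such a module $M$ determines a representation $T(M)$ of the Galois group $G_K$. The arithmetic content of the theory is the following comparison, where $X_r=X\otimes W/p^r$.

\begin{theorem}[\cite{FM}, \cite{Kato}, \cite{Fal}]\label{thm:FM}
Let $X$ be smooth and proper over $W$, and let $i\le p-2$. Then $H^i(X_r,\Omega^\bullet)$ is a Fontaine--Laffaille module, and $T(H^i(X_r,\Omega^\bullet))\simeq H^i(X_\Kb,\bZ/p^r)$.
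\end{theorem}

One would like to have such a statement for varieties with bad reduction. There are versions for semistable reduction \cite{Bre}, \cite{Car} and for semistable reduction with tame descent data \cite{EG}, in which Fontaine--Laffaille modules are replaced by more general objects. They require a model with controlled singularities. For Shimura varieties with deep level at $p$, such models are usually not available. In another direction, Terentiuk \cite{Ter} uses the de Rham stack to construct the Cartier transform for all quasi-syntomic morphisms; see also \cite[\S 2]{Bha26}. The de Rham cohomology that appears there is typically infinite-dimensional for a singular variety \cite{Bha14}, so it does not give a Fontaine--Laffaille module.

We replace the condition on singularities by a positivity condition. The variety is embedded in a smooth $W$-scheme, and we use the de Rham cohomology of the ambient scheme with supports.

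\begin{definition}\label{def:neg}
Let $X$ be a smooth quasi-projective $W$-scheme. A closed subscheme $Z\subset X$ with ideal sheaf $I$ is \emph{negative} if $Z$ is proper over $W$ and $I/I^2$ is a quotient of an ample vector bundle on $Z$.
\end{definition}

A negative subscheme need not be flat over $W$ or a local complete intersection, and its special fiber may be non-reduced. The main result is the following.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth quasi-projective $W$-scheme of relative dimension $n$, and let $Z\subset X$ be negative. Let $i<\min(n,p-1)$ and $r\ge1$.
\begin{itemize}
\item[(1)] The group $M^i=H^i_Z(X_r,\Omega^\bullet)$ has finite length and is a Fontaine--Laffaille module with weights in $[0,i]$. One has $\gr^aM^i=H^{i-a}_Z(X_r,\Omega^a)$.
\item[(2)] There is a canonical $G_K$-equivariant isomorphism
\[T(M^i)\simeq H^i_{Z_\Kb}(X_\Kb,\bZ/p^r).\]
\end{itemize}
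\end{theorem}

The left side of (2) sees only the set underlying the special fiber of $Z$, and the right side sees only the generic fiber of $Z$. Purity turns the right side into ordinary cohomology.

\begin{corollary}\label{cor:smooth}
Let $Z\subset X$ be negative. Let $S$ be an open and closed subscheme of $Z_K$ which is smooth of dimension $d$ and has codimension $c$ in $X_K$. Suppose that $j<d-c$ and $j+2c\le p-2$. Then $H^j(S_\Kb,\bZ/p^r)$ is Fontaine--Laffaille with weights in $[-c,j+c]$. In particular, the ramification group $G_K^v$ acts trivially on $H^j(S_\Kb,\bF_p)$ for $v>(j+2c)/(p-1)$.
\end{corollary}

\subsection{Applications}
Take $k=\overline\bF_p$, so that $G_K$ is the inertia group at $p$. Let $F$ be a CM field in which $p$ is unramified, with maximal totally real subfield $F_0\ne\bQ$. Let $V$ be a hermitian space over $F$ which has signature $(d,1)$ at one real place of $F_0$ and is positive definite at the others. A neat level subgroup $\sK$ gives a smooth projective Shimura variety $\Sh_{\sK}$ of dimension $d$ over $K$. For any $\cO_F\otimes\bZ_p$-lattice $\Lambda\subset V_p=V\otimes\bQ_p$ contained in its dual $\Lambda^\vee$, put
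\[\sK_\Lambda=\{g\in\U(V_p):(g-1)\Lambda^\vee\subset\Lambda\}.\]

\begin{theorem}\label{thm:shimura}
Suppose that $\Lambda^\vee/\Lambda$ can be generated by $c\ge 1$ elements over $\cO_F\otimes\bZ_p$. Let $\sK^p$ be a small level away from $p$, in the sense of \S\ref{ss:models}. If $j<d-c$ and $j+2c\le p-2$, then
\[H^j(\Sh_{\sK_\Lambda\sK^p,\Kb},\bZ/p^r)\]
is Fontaine--Laffaille with weights in $[-c,j+c]$, for every $r$.
\end{theorem}

There is no condition on the exponent of $\Lambda^\vee/\Lambda$. For example, at a place of $F_0$ above $p$ which splits in $F$, the unitary group is $\mathrm{GL}_{d+1}$. The case $c=1$ then covers, for every $m$, the group $\Gamma_1(p^m)$ of integral invertible matrices whose last row is congruent to $(0,\dots,0,1)$ modulo $p^m$. Thus the mod $p$ cohomology of this tower in degrees $j\le\min(d-2,p-4)$ satisfies a ramification bound independent of $m$. One can also pass to infinite level.

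\begin{corollary}\label{cor:infinite}
Let $V_p=V_1\oplus V_2$ be an orthogonal decomposition with $V_2$ free of rank $c\ge1$ over $F\otimes\bQ_p$, and let $\Lambda_1\subset V_1$ be a self-dual lattice. If $j<d-c$ and $j+2c\le p-2$, then
\[\varinjlim_{\sK_p\supset\U(\Lambda_1)}H^j(\Sh_{\sK_p\sK^p,\Kb},\bZ/p^r)\]
is an increasing union of Fontaine--Laffaille representations with weights in $[-c,j+c]$.
\end{corollary}

\subsection{The method and earlier work}
Part (1) of Theorem \ref{thm:main} is proved by the length count of Fontaine--Messing and Kato. Negativity supplies the finiteness that usually comes from properness. Degeneration in a range of degrees on pseudoconvex manifolds goes back to Ohsawa \cite{Ohs}, and Bauer and Kosarew \cite{BK} treated it by the method of Deligne and Illusie.

The syntomic comparison identifies $T(M^i)$ with cohomology supported in the whole tube of $Z_k$. The tube contains $Z_K$ but is much larger, and the main step is to show that the difference is invisible in degrees less than $n$. For this we contract $Z$ and apply Bhatt's estimate for the local cohomology of $\cO^+/p$ with perverse coefficients \cite{Bha20}. The comparison between algebraic and rigid generic fibers in the absence of properness has also been studied by Kubrak and Prikhodko \cite{KP}.

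For Theorem \ref{thm:shimura} we realize $\Sh_{\sK_\Lambda\sK^p}$ inside a special cycle of Kudla and Rapoport \cite{KR} on a larger Shimura variety with good reduction. Embedding a lattice in a self-dual one is a device used by Madapusi Pera \cite{MP} to construct integral models. The description of the conormal sheaf is a form of the adjunction formula for special divisors; compare \cite{BHY}. Together with a suitable level away from $p$, it makes the cycle negative.

With $\bQ_p$-coefficients and $X$ proper, the analogue of Corollary \ref{cor:smooth} is easy: the Gysin map to $H^{j+2c}(X_\Kb,\bQ_p)$ is injective by \cite{BG}. That argument uses hard Lefschetz and says nothing about torsion classes.

We do not obtain the weight interval $[0,j]$ that holds in the case of good reduction. In particular we do not prove that $\gr^0M^i=H^i_Z(X_r,\cO)$ vanishes when $Z$ is nowhere dense. For $r=1$ this is Grauert--Riemenschneider vanishing for the contraction of $Z_k$. It is the local form of the question whether vanishing for nef and big line bundles holds on liftable varieties (see \cite[\S 11]{EV}), and we leave that question open.

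\subsection{Conventions}
\begin{itemize}
\item[1.] We write $W_r=W/p^r$. Differential forms on $X_r$ are relative to $W_r$, and $H^*_Z(X_r,-)$ is cohomology with supports in the closed set $Z_k$.
\item[2.] We write $C$ for the completion of $\Kb$. An $\cO_C$-module is \emph{almost zero} if it is killed by the maximal ideal. Ramification groups have Serre's upper numbering.
\item[3.] For $Y$ of finite type over $W$, the nearby cycles functor $R\Psi$ is the direct image along $Y_\Kb\to Y_{\cO_\Kb}$ followed by restriction to $Y_\kb$.
\end{itemize}

\section{Preliminaries}

\subsection{Fontaine--Laffaille modules}
Put $s=p-2$. A \emph{Fontaine--Laffaille module} with weights in $[0,h]$, where $h\le s$, is a $W$-module $M$ of finite length with the following data. It has a decreasing filtration with $\Fil^0M=M$ and $\Fil^{h+1}M=0$. It has Frobenius-semilinear maps $\varphi_a:\Fil^aM\to M$ such that $\varphi_a|_{\Fil^{a+1}}=p\varphi_{a+1}$ and $\sum_a\varphi_a(\Fil^aM)=M$.

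The ring $\Acr$ also has a filtration and divided Frobenii $\varphi_b$ for $b\le p-1$. On
\[\Fil^s(\Acr\otimes_WM)=\sum_a\Fil^{s-a}\Acr\otimes_W\Fil^aM\]
one defines $\varphi_s$ by the maps $\varphi_{s-a}\otimes\varphi_a$.

\begin{theorem}[\cite{FL}, {\cite[Ch.~II, \S3]{Kato}}]\label{thm:FL}
The map $1-\varphi_s:\Fil^s(\Acr\otimes M)\to\Acr\otimes M$ is surjective. The functor $T(M)=\ker(1-\varphi_s)(-s)$ to finite $\bZ_p[G_K]$-modules is exact and fully faithful, and it preserves lengths. Its essential image on modules with weights in $[0,h]$ is closed under subobjects and quotients.
\end{theorem}

We call a $G_K$-module $E$ \emph{Fontaine--Laffaille with weights in $[a,b]$} if $E(a)\simeq T(M)$ for some $M$ with weights in $[0,b-a]$. If moreover $pE=0$, then $G_K^v$ acts trivially on $E$ for $v>(b-a)/(p-1)$, by \cite{Fon} and \cite{Abr}.

\subsection{Syntomic complexes}\label{ss:syn}
Let $X$ be smooth and quasi-projective over $W$. Embed it in $\bP^N_W$, which carries the Frobenius lift raising the coordinates to the $p$-th power. Let $\cD_r$ be the de Rham complex of the PD-envelope of $X_r$ in $\bP^N_{W_r}$, with its PD-filtration. We recall the following facts from \cite{FM} and \cite{Kato}.
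\begin{itemize}
\item[(D1)] The complexes $\Fil^a\cD_r$ are termwise flat over $W_r$ and compatible with reduction in $r$. There are natural quasi-isomorphisms $\Fil^a\cD_r\to\Omega^{\ge a}_{X_r}$.
\item[(D2)] For $0\le a\le p-1$ there are semilinear maps of complexes $\varphi_a=\varphi/p^a:\Fil^a\cD_r\to\cD_r$. They satisfy $\varphi_{a-1}|_{\Fil^{a}}=p\varphi_{a}$ for $1\le a\le p-1$.
\item[(D3)] For $r=1$ and $a\le p-2$, the map $\varphi_a$ factors through $\gr^a\cD_1\simeq\Omega^a[-a]$ and induces the inverse Cartier isomorphism on $\cH^a$. On $\cH^{p-1}$, the map $\varphi_{p-1}$ induces the restriction of the inverse Cartier isomorphism to closed forms.
\end{itemize}
View $\Acr\otimes_W\cD_r$ as a complex of \'etale sheaves on $X_\kb$, and define $\Fil^s$ and $\varphi_s$ on it by the same formulas as for modules. By the K\"unneth formula, the syntomic complex of $X_{\cO_\Kb}$ is
\[\cS_r=\fib\bigl(1-\varphi_s:\Fil^s(\Acr\otimes_W\cD_r)\to\Acr\otimes_W\cD_r\bigr).\]

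\begin{theorem}[{\cite[Ch.~I, Theorem 4.3]{Kato}}]\label{thm:kato}
There is a canonical $G_K$-equivariant isomorphism $\cS_r\simeq\tau^{\le s}R\Psi(\bZ/p^r(s))$ on $X_\kb$.
\end{theorem}

This is a statement about sheaves, and it does not require $X$ to be proper.

\subsection{Negative subschemes}
From here through Section \ref{s:nearby}, $X$ is smooth and quasi-projective of relative dimension $n$ over $W$, and $Z\subset X$ is negative with ideal sheaf $I$.

\begin{lemma}\label{lem:serre}
Let $\cF$ be a coherent sheaf on $X$. Then $H^q(X,I^m\cF/I^{m+1}\cF)=0$ for all $q>0$ and $m\gg0$.
\end{lemma}
\begin{proof}
Choose a surjection $\cN\to I/I^2$ with $\cN$ ample on $Z$. Then $\bigoplus_mI^m\cF/I^{m+1}\cF$ is a finitely generated graded $\Sym\cN$-module. It defines a coherent sheaf $\cG$ on $\pi:\bP(\cN)\to Z$, and $R\pi_*\cG(m)=I^m\cF/I^{m+1}\cF$ for $m\gg0$. Since $\cO(1)$ is ample on the proper $W$-scheme $\bP(\cN)$, the claim is Serre vanishing.
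\end{proof}

\begin{lemma}\label{lem:finite}
Let $\cE$ be a vector bundle on $X_r$. Then $H^b_Z(X_r,\cE)$ has finite length for $b<n$.
\end{lemma}
\begin{proof}
Filtering by powers of $p$, we may assume $r=1$. Put $\cF=\cE^\vee\otimes\Omega^n_{X_1}$. We have
\[H^b_Z(X_1,\cE)=\varinjlim_m\Ext^b_{X_1}(\cO_{X_1}/I^m\cO_{X_1},\cE).\]
By Serre duality for sheaves with proper support, the $m$-th term is dual to the finite-dimensional space $H^{n-b}(X_1,\cF/I^m\cF)$. As $n-b>0$, Lemma \ref{lem:serre} shows that the transition maps are isomorphisms for $m\gg0$.
\end{proof}

\begin{lemma}\label{lem:contract}
Suppose $Z$ is non-empty. There are an algebraic space $Y$ of finite type over $W$, a proper map $f:X\to Y$ and a point $y\in Y(k)$ such that $f|_{X\smallsetminus Z}$ is an open immersion and $f^{-1}(y)=Z_k$ as sets.
\end{lemma}
\begin{proof}
We apply Artin's contraction theorem \cite[Theorem 6.2]{Art} to the proper map $g:Z\to Y_0$, where $Y_0\subset\Spec W$ is the scheme-theoretic image of $Z$. The theorem produces a proper map $f:X\to Y$ which induces $g$ over a closed subset $Y_0\subset Y$ and is an isomorphism over its complement. It has two hypotheses. The first is that $R^1g_*(I^m\cF/I^{m+1}\cF)=0$ for every coherent $\cF$ and $m\gg0$, which is Lemma \ref{lem:serre}. The second is that
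\[g_*(\cO_X/I^m)\times_{g_*\cO_Z}\cO_{Y_0}\to\cO_{Y_0}\]
is surjective for every $m$. This holds because the source is a $W$-algebra and the target is a quotient of $W$. We take $y$ to be the closed point of $Y_0$.
\end{proof}

\section{De Rham cohomology with supports}

Fix $r$, and abbreviate $H^m(\Fil^a)=H^m_Z(X_r,\Fil^a\cD_r)$ and $M^m=H^m(\Fil^0)$. By (D1) and Lemma \ref{lem:finite}, these groups have finite length for $m<n$.

\begin{construction}
Define $\widetilde\cD_r$ by the exact sequence of complexes
\begin{equation}\label{eq:tilde}
0\to\bigoplus_{a=1}^{p-1}\Fil^a\cD_r\xrightarrow{\ \alpha\ }\bigoplus_{a=0}^{p-1}\Fil^a\cD_r\to\widetilde\cD_r\to0.
\end{equation}
Here the $a$-th component of $\alpha(x_1,\dots,x_{p-1})$ is $x_{a+1}-px_a$, with $x_0=x_p=0$. By (D2), the map $\sum_a\varphi_a$ kills the image of $\alpha$. It therefore defines a semilinear map $\Phi:\widetilde\cD_r\to\cD_r$.
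\end{construction}

\begin{lemma}\label{lem:Phi}
The map $\Phi$ induces a bijection $H^m_Z(X_r,\widetilde\cD_r)\to M^m$ for $m\le p-2$.
\end{lemma}
\begin{proof}
It suffices to show that the cone of $\Phi$ has no cohomology sheaves in degrees less than $p-1$. By the flatness in (D1), we may assume $r=1$. Then
\[\widetilde\cD_1=\bigoplus_{a=0}^{p-2}\gr^a\cD_1\oplus\Fil^{p-1}\cD_1.\]
By (D3), $\Phi$ is bijective on $\cH^m$ for $m\le p-2$ and injective on $\cH^{p-1}$.
\end{proof}

\begin{lemma}\label{lem:strict}
Let $i<\min(n,p-1)$.
\begin{itemize}
\item[(1)] For $m\le i$ one has $M^m=\sum_a\varphi_a(H^m(\Fil^a))$.
\item[(2)] For $m\le i+1$ and all $a$, the map $H^m(\Fil^a)\to M^m$ is injective.
\end{itemize}
\end{lemma}
\begin{proof}
For $m\le i$, the sequence \eqref{eq:tilde} and Lemma \ref{lem:Phi} give an exact sequence
\[\bigoplus_{a=1}^{p-1}H^m(\Fil^a)\xrightarrow{\alpha^m}\bigoplus_{a=0}^{p-1}H^m(\Fil^a)\xrightarrow{\sum\varphi_a}M^m\to\ker(\alpha^{m+1})\to0.\]
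The map $\alpha^0$ is injective, since its source is zero. Suppose that $\alpha^m$ is injective for some $m\le i$. The first three terms have finite length, and the cokernel of $\alpha^m$ has the same length as $H^m(\Fil^0)=M^m$. This cokernel injects semilinearly into $M^m$, and $k$ is perfect. Hence $\sum\varphi_a$ is surjective and $\alpha^{m+1}$ is injective. By induction, (1) holds and $\alpha^m$ is injective for all $m\le i+1$.

For (2), note that $H^m(\Fil^a)=0$ for $a>m$, and that $m\le p-1$. Suppose that $H^m(\Fil^a)\to H^m(\Fil^{a-1})$ has non-zero kernel for some $1\le a\le p-1$. The kernel is killed by $p^r$, so it contains an element $x\ne0$ with $px=0$. Placed in the $a$-th summand, $x$ lies in the kernel of $\alpha^m$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
By Lemma \ref{lem:strict}(2), the groups $\Fil^aM^i=H^i(\Fil^a)$ form a filtration of $M^i$, and $\Fil^{i+1}M^i=0$. By (D2) and Lemma \ref{lem:strict}(1), the maps $\varphi_a$ make $M^i$ a Fontaine--Laffaille module. Injectivity in degrees $i$ and $i+1$ gives $\gr^aM^i=H^i_Z(X_r,\Omega^a[-a])$.
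\end{proof}

\section{Nearby cycles and the comparison}\label{s:nearby}

\subsection{Local cohomology of nearby cycles}
Let $Y$ be a flat affine $W$-scheme of finite type and let $y$ be a closed point of $Y_\kb$. Let $\mathcal Y$ be the adic generic fiber of the $p$-adic completion of $Y_{\cO_C}$. Let $\mathcal Y^\circ\subset\mathcal Y$ be the generic fiber of the formal open complement of $y$. For a complex $\cG$ of \'etale sheaves on $\mathcal Y$, put
\[H^m_y(\cG)=H^m\fib\bigl(R\Gamma(\mathcal Y,\cG)\to R\Gamma(\mathcal Y^\circ,\cG)\bigr).\]
A bounded constructible complex $P$ of $\bF_p$-sheaves on $Y_\Kb$ pulls back to $\mathcal Y$. Huber's comparison of nearby cycles \cite[Theorem 3.5.13]{Hub} gives
\begin{equation}\label{eq:huber}
H^m_y(P)=H^m_{\{y\}}(Y_\kb,R\Psi P).
\end{equation}
We use the following case of the almost left $t$-exactness of the $p$-adic Riemann--Hilbert functor.

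\begin{theorem}[{\cite[\S\S3--4]{Bha20}}]\label{thm:bhatt}
If $P\in{}^pD^{\ge0}$ for the middle perversity, then $H^m_y(P\otimes\cO^+/p)$ is almost zero for $m<0$.
\end{theorem}

An almost zero module can have non-zero Frobenius-fixed vectors, so a single Artin--Schreier sequence does not suffice to pass to $P$. We use a family of them.

\begin{lemma}\label{lem:costalk}
If $P\in{}^pD^{\ge0}$, then $H^m_{\{y\}}(Y_\kb,R\Psi P)=0$ for $m<0$.
\end{lemma}
\begin{proof}
\textit{Step 1.} For $a\in\cO_C$ with $|p|<|a|^p$, put $b_a=pa^{1-p}$. We claim that
\begin{equation}\tag{$E_a$}
0\to\bF_p\xrightarrow{\ 1\mapsto a\ }\cO^+/b_a\xrightarrow{\ x\mapsto x^p-a^{p-1}x\ }\cO^+/p\to0
\end{equation}
is an exact sequence of \'etale sheaves on $\mathcal Y$. The second map is well defined because $p$ divides $b_a^p$ and $a^{p-1}b_a$. The first is injective because $|b_a|<|a|$. A geometric stalk of $\cO^+/p$ is $R/p$ for a valuation ring $R$ with algebraically closed fraction field, so the second map is surjective. Finally,
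\[x^p-a^{p-1}x=\prod_{\zeta\in\mu_{p-1}\cup\{0\}}(x-\zeta a),\]
and at most one factor has absolute value less than $|a|$. If the product is divisible by $p$, the smallest factor is therefore divisible by $b_a$. This proves exactness in the middle.

If $a'\in\cO_C$ and $|p|<|aa'|^p$, there is a map of exact sequences $(E_a)\to(E_{aa'})$. It is the identity on the left, multiplication by $a'$ in the middle, and multiplication by $a'^p$ on the right.

\textit{Step 2.} Choose $a$ with $|p|<|a|^{2p}<1$, and tensor $(E_1)\to(E_a)\to(E_{a^2})$ with $P$. Let $\xi\in H^m_y(P)$ with $m<0$. Its image in $H^m_y(P\otimes\cO^+/p)$ under $(E_1)$ is killed by $a$, by Theorem \ref{thm:bhatt}. Hence its image in $H^m_y(P\otimes\cO^+/b_a)$ under $(E_a)$ is zero. So $\xi=\delta_a(z)$ for some $z\in H^{m-1}_y(P\otimes\cO^+/p)$, where $\delta_a$ is the boundary map of $(E_a)$. Then $\xi=\delta_{a^2}(a^pz)$, and $a^pz=0$ by Theorem \ref{thm:bhatt} again. We conclude by \eqref{eq:huber}.
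\end{proof}

\subsection{From the tube to the subscheme}

\begin{lemma}\label{lem:tube}
There is a canonical $G_K$-equivariant map
\[H^i_{Z_\Kb}(X_\Kb,\bZ/p^r)\to H^i_{Z_\kb}(X_\kb,R\Psi(\bZ/p^r)),\]
and it is an isomorphism for $i<n$.
\end{lemma}
\begin{proof}
We may assume $Z$ is non-empty. Let $\iota:Z_\Kb\to X_\Kb$ be the inclusion and $u$ the inclusion of its open complement. Apply $R\Gamma_{Z_\kb}(X_\kb,R\Psi(-))$ to the triangle
\[\iota_*\iota^!\bZ/p^r\to\bZ/p^r\to Ru_*\bZ/p^r.\]
The nearby cycles of the first term are supported on $Z_\kb$. Since $Z$ is proper over $W$, proper base change identifies their cohomology with $H^*(Z_\Kb,\iota^!\bZ/p^r)=H^*_{Z_\Kb}(X_\Kb,\bZ/p^r)$. This defines the map. By d\'evissage in $r$, it remains to prove that
\[H^i_{Z_\kb}(X_\kb,R\Psi Ru_*\bF_p)=0\qquad(i<n).\]

Let $f:X\to Y$ and $y$ be as in Lemma \ref{lem:contract}. Nearby cycles commute with proper direct image, and $f^{-1}(y)=Z_k$. The group in question is therefore
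\[H^{i-n}_{\{y\}}(Y_\kb,R\Psi P),\qquad P=R(f\circ u)_*\bF_p[n].\]
The map $f\circ u$ is an open immersion of a smooth variety of dimension $n$ in characteristic zero. Hence $P$ is constructible and lies in ${}^pD^{\ge0}$. The displayed group is unchanged if we pass to an affine \'etale neighbourhood of $y$ and then push forward along a closed embedding in an affine space over $W$. Both operations preserve ${}^pD^{\ge0}$. So the group vanishes by Lemma \ref{lem:costalk}.
\end{proof}

\subsection{Cohomology comparison}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
\textit{Step 1.} Since $i\le s$, the truncation in Theorem \ref{thm:kato} does not affect cohomology in degree $i$. Together with Lemma \ref{lem:tube}, this gives
\[H^i_{Z_\Kb}(X_\Kb,\bZ/p^r)(s)\simeq H^i_{Z_\kb}(X_\kb,\cS_r).\]

\textit{Step 2.} The ring $\Acr/p^r$ and the graded pieces of its filtration are flat, hence free, over $W_r(\kb)$. Choose a decomposition $\Acr/p^r=\bigoplus_{b=0}^sB_b$ into free $W_r(\kb)$-modules such that $\Fil^b=\bigoplus_{b'\ge b}B_{b'}$ for $b\le s$. Then
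\[\Fil^s(\Acr\otimes_W\cD_r)=\bigoplus_{b=0}^sB_b\otimes_W\Fil^{s-b}\cD_r\]
as complexes of sheaves. The terms of $\Omega^{\ge a}_{X_r}$ are quasi-coherent. Their cohomology with supports is therefore the same in the Zariski and \'etale topologies, and it commutes with direct sums and flat base change. By (D1), the $m$-th cohomology of the displayed complex with supports in $Z_\kb$ is $\bigoplus_bB_b\otimes_WH^m(\Fil^{s-b})$.

For $m\le i$, Lemma \ref{lem:strict}(2) shows that this group maps injectively to
\[H^m_{Z_\kb}(X_\kb,\Acr\otimes_W\cD_r)=\Acr\otimes_WM^m,\]
with image $\Fil^s(\Acr\otimes_WM^m)$. This map does not depend on the $B_b$ and is $G_K$-equivariant. It respects $\varphi_s$, since on both sides $\varphi_s$ is given by the maps $\varphi_{s-a}\otimes\varphi_a$.

\textit{Step 3.} By part (1), $M^{i-1}$ and $M^i$ are Fontaine--Laffaille modules. By Theorem \ref{thm:FL}, the map $1-\varphi_s$ is surjective in degree $i-1$. The long exact sequence defining $\cS_r$ now gives
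\[H^i_{Z_\kb}(X_\kb,\cS_r)=\ker\bigl(1-\varphi_s:\Fil^s(\Acr\otimes M^i)\to\Acr\otimes M^i\bigr)=T(M^i)(s).\]
Combining this with Step 1 and twisting by $-s$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
Put $i=j+2c$. Then $i\le p-2$ and $i<d+c=n$. By purity, $H^j(S_\Kb,\bZ/p^r)(-c)$ is isomorphic to $H^i_{S_\Kb}(X_\Kb,\bZ/p^r)$. This is a direct summand of $H^i_{Z_\Kb}(X_\Kb,\bZ/p^r)\simeq T(M^i)$. The claims follow from Theorem \ref{thm:FL} and the ramification bound recalled after it.
\end{proof}

\section{Unitary Shimura varieties}

\subsection{Integral models}\label{ss:models}
Let $k=\overline\bF_p$, and let $F/F_0$ be as in the introduction. Fix embeddings of $\overline\bQ$ in $\mathbf C$ and in $\Kb$. Since $p$ is unramified in $F$, the complex embeddings of $F$ correspond to the ring maps $\tau:\cO_F\to W$. Fix a CM type $\Sigma$ and $\tau_0\in\Sigma$. We say that a hermitian space over $F$ has \emph{type} $(d,1)$ if its signature is $(d,1)$ at $\tau_0$ and $(d+1,0)$ at the other elements of $\Sigma$. Fix an abelian scheme $A_0/W$ with complex multiplication by $\cO_F$ of type $\Sigma$, and a compatible polarization $\lambda_0$ of degree prime to $p$.

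Let $V$ have type $(d,1)$. We call a compact open subgroup $\sK^p\subset\U(V\otimes\bA_f^p)$ \emph{small} if it preserves a lattice $L$ and acts trivially on $L/\ell L$ for some odd prime $\ell\ne p$. Small subgroups are neat. We use the moduli description of Rapoport, Smithling and Zhang \cite[\S\S3--4]{RSZ}, with the CM abelian variety fixed to be $A_0$.

\begin{itemize}
\item[(S1)] For $\sK=\sK_p\sK^p$ with $\sK^p$ small, the Shimura variety $\Sh_\sK=\Sh_\sK(V)$ is smooth and projective of dimension $d$ over $K$. It classifies triples $(A,\lambda,\bar\eta)$ up to isogeny. Here $(A,\lambda)$ is a polarized abelian scheme with a compatible $F$-action of the signature of $V$, and $\bar\eta$ is a $\sK$-orbit of isometries
\[V\otimes\bA_f\to\Hom_F(\widehat VA_0,\widehat VA).\]
We write $\widehat V$ for the rational adelic Tate module. The form on the target is $(y,y')=\lambda_0^{-1}y'^\vee\lambda y$.
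\item[(S2)] If $\sK_p$ is the stabilizer of a self-dual lattice, then $\Sh_\sK$ has a smooth projective model over $W$. It classifies triples $(A,\lambda,\bar\eta^p)$ up to prime-to-$p$ isogeny. Here $\cO_F\otimes\bZ_{(p)}$ acts on $A$, the degree of $\lambda$ is prime to $p$, and $\bar\eta^p$ is a $\sK^p$-orbit of isometries away from $p$. The line bundle $\det\Lie(A)^\vee$ is ample on this model; see \cite[\S7.2]{Lan}.
\end{itemize}
The signature condition says that $\Lie(A)_\tau$ has rank $d$ for $\tau=\tau_0$, rank $1$ for $\tau=\bar\tau_0$, rank $d+1$ for the other $\tau\in\Sigma$, and rank $0$ for the remaining $\tau$.

\subsection{An ambient variety with good reduction}
Fix $V$, $\Lambda$, $c$ and $\sK^p$ as in Theorem \ref{thm:shimura}; we may assume $c\le d$. Put $O=\cO_F\otimes\bZ_p$.

\begin{lemma}\label{lem:lattice}
There are totally positive $b_1,\dots,b_c\in\cO_{F_0}$ with the following property. Let
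\[V^\sharp=V\oplus Fx_1\oplus\dots\oplus Fx_c,\qquad (x_i,x_i)=b_i,\]
be the orthogonal sum. Then $V^\sharp_p$ contains a self-dual lattice $\Lambda^\sharp$ which contains all the $x_i$, and whose stabilizer in $\U(V_p)$ is $\sK_\Lambda$.
\end{lemma}
\begin{proof}
Since $F/F_0$ is unramified above $p$, the lattice $\Lambda$ has an orthogonal $O$-basis $e_1,\dots,e_{d+1}$, and every unit of $\cO_{F_0}\otimes\bZ_p$ is a norm from $O^\times$. Reordering the basis at each place above $p$, we may assume that $(e_i,e_i)$ is a unit for $i>c$. For $i\le c$, choose a totally positive $b_i\in\cO_{F_0}$ with the same valuation as $(e_i,e_i)$ at each place above $p$. After rescaling $e_i$ by a unit, $(e_i,e_i)=-b_i$.

Put $w_i=(x_i+e_i)/b_i$. Then $(w_i,w_i)=0$ and $(w_i,x_i)=1$. Hence
\[\Lambda^\sharp=\bigoplus_{i\le c}(Ox_i\oplus Ow_i)\oplus\bigoplus_{i>c}Oe_i\]
is self-dual. Its intersection with $V_p$ is $\Lambda$, and its orthogonal projection to $V_p$ is $\Lambda^\vee$. An element $g\in\U(V_p)$ stabilizes $\Lambda^\sharp$ if and only if $(g-1)\Lambda^\sharp\subset\Lambda^\sharp$. This is equivalent to $(g-1)\Lambda^\vee\subset\Lambda$.
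\end{proof}

\begin{construction}\label{cons:X}
Let $L$ and $\ell$ be as in the definition of smallness for $\sK^p$. Scaling $L$, we assume that the hermitian form is integral on it. Let $L^\sharp\subset V^\sharp\otimes\bA^p_f$ be the lattice generated by $L$ and the $x_i$. For $N$ prime to $p$, let $\sK(N)$ be the group of isometries of $L^\sharp$ acting trivially on $L^\sharp/NL^\sharp$. Choose $N$ divisible by $\ell$ such that
\begin{itemize}
\item[(a)] $\sK(N)\cap\U(V\otimes\bA_f^p)\subset\sK^p$, and
\item[(b)] $N^2>4b_i$ at every real place of $F_0$, for all $i$.
\end{itemize}
The group $\sK^p$ normalizes $\sK(N)$, so $\sK^{\sharp,p}=\sK^p\sK(N)$ is a small subgroup. By (a), its subgroup fixing all the $x_i$ is $\sK^p$. Every $g\in\sK^{\sharp,p}$ satisfies $gx_i-x_i\in NL^\sharp$.

The space $V^\sharp$ has type $(d+c,1)$. Let $X$ be the model (S2) of $\Sh_{\sK^\sharp}(V^\sharp)$, where $\sK^\sharp=\U(\Lambda^\sharp)\sK^{\sharp,p}$. It is smooth and projective over $W$ of relative dimension $d+c$.

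Let $Z$ classify a point $(A,\lambda,\bar\eta^p)$ of $X$ together with
\[y_1,\dots,y_c\in\Hom_{\cO_F}(A_0,A)\otimes\bZ_{(p)}\]
such that, at each geometric point, some $\eta\in\bar\eta^p$ satisfies $\eta(x_i)=y_i$ for all $i$. This condition is open and closed, and it forces $(y_i,y_{i'})=(x_i,x_{i'})$. Thus $Z$ is a special cycle in the sense of Kudla and Rapoport, and it is finite and unramified over $X$ \cite[\S2]{KR}.
\end{construction}

\begin{lemma}\label{lem:generic}
The variety $\Sh_{\sK_\Lambda\sK^p}(V)$ is an open and closed subscheme of $Z_K$.
\end{lemma}
\begin{proof}
On $Z_K$ we have the lisse sheaf of hermitian lattices $\Hom_O(T_pA_0,T_pA)$ with its sections $y_i$. The locus $S$ where its stalk, with these sections, is isomorphic to $(\Lambda^\sharp,x_1,\dots,x_c)$ is open and closed.

Over $S$, the $y_i$ give an orthogonal decomposition of $A$ up to isogeny as $A'\times A_0^c$, where the $i$-th copy of $A_0$ is polarized by $b_i\lambda_0$. The factor $A'$ has the signature of $V$. The isometries in the $\sK^\sharp$-orbit $\bar\eta$ which send each $x_i$ to $y_i$ form a single orbit under $\sK^\sharp\cap\U(V\otimes\bA_f)$. By Lemma \ref{lem:lattice} and (a), this group is $\sK_\Lambda\sK^p$. Restricting these isometries to $V$ gives a level structure on $A'$. This defines $S\to\Sh_{\sK_\Lambda\sK^p}(V)$, and $A'\mapsto A'\times A_0^c$ is its inverse.
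\end{proof}

\subsection{Negativity of the special cycle}

\begin{lemma}\label{lem:embedding}
The map $Z\to X$ is a closed immersion.
\end{lemma}
\begin{proof}
The map is finite and unramified, so it suffices to prove that it is injective on geometric points. Let $(y_i)$ and $(y_i')$ lie over the same geometric point of $X$. Write $y_i=\eta(x_i)$ and $y_i'=\eta(gx_i)$ with $g\in\sK^{\sharp,p}$, and put $z=(y_i'-y_i)/N$.

The element $(z,z)\in F_0$ is integral away from $p$, because $z\in\eta(L^\sharp)$. It is integral above $p$, because $N$ and $\deg\lambda_0$ are prime to $p$. The form on $\Hom_{\cO_F}(A_0,A)\otimes\bQ$ is totally positive definite. So the triangle inequality and (b) give $0\le(z,z)\le4b_i/N^2<1$ at every real place. An algebraic integer with this property is zero. Hence $z=0$.
\end{proof}

Let $A$ now be the universal abelian scheme on $X$. Its de Rham homology is the direct sum of vector bundles $H_\tau$, with Hodge filtrations
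\[0\to\Fil_\tau\to H_\tau\to\Lie(A)_\tau\to0.\]
Put $\cL=\Lie(A)_{\bar\tau_0}^\vee$, a line bundle on $X$.

\begin{lemma}\label{lem:ample}
The line bundle $\cL$ is ample.
\end{lemma}
\begin{proof}
The polarization identifies $\Fil_{\tau_0}$ with $\cL$. For $\tau\in\Sigma\smallsetminus\{\tau_0\}$ we have $\Lie(A)_\tau=H_\tau$. Therefore
\[\det\Lie(A)^\vee\simeq\cL^{\otimes2}\otimes\bigotimes_{\tau\in\Sigma}\det H_\tau^\vee.\]
Each $\det H_\tau$ carries the Gauss--Manin connection, so it is numerically trivial on $X_K$. By specialization it is numerically trivial on $X_k$. Thus $\cL^{\otimes2}$ is numerically equivalent on $X_k$ to an ample line bundle, by (S2). So $\cL$ is ample on $X_k$, and hence on $X$.
\end{proof}

\begin{lemma}\label{lem:negative}
Let $I$ be the ideal of $Z$ in $X$. There is a surjection $\cL|_Z^{\oplus c}\to I/I^2$. In particular, $Z$ is negative.
\end{lemma}
\begin{proof}
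Let $Z'=V(I^2)$. For each $m$, the immersion $Z_m\subset Z'_m$ of the reductions modulo $p^m$ is defined by a square-zero ideal. Give this ideal the trivial divided powers. By Grothendieck--Messing theory \cite[Ch.~V]{Mes}, the homomorphism $y_i$ over $Z_m$ induces an $\cO_F$-linear map of de Rham homology over $Z'_m$. Moreover, $y_i$ lifts to a closed subscheme $Z_m\subset T\subset Z'_m$ if and only if the resulting maps
\[\Fil_\tau(A_0)\otimes_W\cO_{Z'_m}\to\Lie(A)_\tau|_{Z'_m}\]
vanish on $T$ for all $\tau$.

The source is zero for $\tau\in\Sigma$. Among the $\tau\notin\Sigma$, the target is non-zero only for $\tau=\bar\tau_0$. Fix a basis of the rank one $W$-module $\Fil_{\bar\tau_0}(A_0)$. The obstruction to lifting $y_i$ is then a single section $\sigma_{i,m}$ of $\cL^{-1}$ on $Z'_m$. By Lemma \ref{lem:embedding}, all the $y_i$ lift to $T$ if and only if $T\subset Z$. So the common zero scheme of the $\sigma_{i,m}$ is $Z_m$.

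These sections are compatible as $m$ varies. Since $Z'$ is proper over $W$, they come from sections $\sigma_i$ of $\cL^{-1}|_{Z'}$, whose common zero scheme is $Z$. The $\sigma_i$ thus define a surjection from $\cL|_{Z'}^{\oplus c}$ onto the ideal $I/I^2$ of $Z$ in $Z'$. It factors through $\cL|_Z^{\oplus c}$, which is ample by Lemma \ref{lem:ample}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shimura}]
By Lemmas \ref{lem:embedding} and \ref{lem:negative}, $Z$ is a negative subscheme of $X$. By Lemma \ref{lem:generic}, $\Sh_{\sK_\Lambda\sK^p}(V)$ is open and closed in $Z_K$. It is smooth of dimension $d$, and it has codimension $c$ in $X_K$. Apply Corollary \ref{cor:smooth}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:infinite}]
Choose a lattice $\Lambda_2\subset V_2$ contained in its dual, and put $\Lambda(m)=\Lambda_1\oplus p^m\Lambda_2$. Then $\Lambda(m)^\vee/\Lambda(m)$ is generated by $c$ elements. The groups $\sK_{\Lambda(m)}$ decrease with $m$, and their intersection is $\U(\Lambda_1)$. So they are cofinal among the compact open subgroups containing $\U(\Lambda_1)$. The colimit is the increasing union of the images of the cohomology groups at these levels. Each image is Fontaine--Laffaille with weights in $[-c,j+c]$, by Theorems \ref{thm:shimura} and \ref{thm:FL}.
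\end{proof}

\begin{thebibliography}{Bha26}

\bibitem[Abr90]{Abr} V.~Abrashkin, \emph{Ramification in \'etale cohomology}, Invent. Math. 101 (1990).

\bibitem[Art70]{Art} M.~Artin, \emph{Algebraization of formal moduli II. Existence of modifications}, Ann. of Math. 91 (1970).

\bibitem[BG71]{BG} S.~Bloch and D.~Gieseker, \emph{The positivity of the Chern classes of an ample vector bundle}, Invent. Math. 12 (1971).

\bibitem[Bha14]{Bha14} B.~Bhatt, \emph{Torsion in the crystalline cohomology of singular varieties}, Doc. Math. 19 (2014).

\bibitem[Bha20]{Bha20} B.~Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem[Bha26]{Bha26} B.~Bhatt, \emph{Non-abelian $p$-adic Hodge theory and stacks}, arXiv:2611.13877.

\bibitem[BHY15]{BHY} J.~Bruinier, B.~Howard and T.~Yang, \emph{Heights of Kudla--Rapoport divisors and derivatives of $L$-functions}, Invent. Math. 201 (2015).

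\bibitem[BK89]{BK} I.~Bauer and S.~Kosarew, \emph{On the Hodge spectral sequence for some classes of non-complete algebraic manifolds}, Math. Ann. 284 (1989).

\bibitem[Bre98]{Bre} C.~Breuil, \emph{Cohomologie \'etale de $p$-torsion et cohomologie cristalline en r\'eduction semi-stable}, Duke Math. J. 95 (1998).

\bibitem[Car08]{Car} X.~Caruso, \emph{Conjecture de l'inertie mod\'er\'ee de Serre}, Invent. Math. 171 (2008).

\bibitem[DI87]{DI} P.~Deligne and L.~Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987).

\bibitem[EG15]{EG} M.~Emerton and T.~Gee, \emph{$p$-adic Hodge-theoretic properties of \'etale cohomology with mod $p$ coefficients, and the cohomology of Shimura varieties}, Algebra Number Theory 9 (2015).

\bibitem[EV92]{EV} H.~Esnault and E.~Viehweg, \emph{Lectures on vanishing theorems}, DMV Seminar 20, Birkh\"auser, 1992.

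\bibitem[Fal89]{Fal} G.~Faltings, \emph{Crystalline cohomology and $p$-adic Galois representations}, in: Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.

\bibitem[FL82]{FL} J.-M.~Fontaine and G.~Laffaille, \emph{Construction de repr\'esentations $p$-adiques}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem[FM87]{FM} J.-M.~Fontaine and W.~Messing, \emph{$p$-adic periods and $p$-adic \'etale cohomology}, Contemp. Math. 67 (1987).

\bibitem[Fon93]{Fon} J.-M.~Fontaine, \emph{Sch\'emas propres et lisses sur $\bZ$}, in: Proceedings of the Indo-French Conference on Geometry (Bombay, 1989), Hindustan Book Agency, 1993.

\bibitem[Hub96]{Hub} R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem[Kat87]{Kato} K.~Kato, \emph{On $p$-adic vanishing cycles (application of ideas of Fontaine--Messing)}, Adv. Stud. Pure Math. 10 (1987).

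\bibitem[KP24]{KP} D.~Kubrak and A.~Prikhodko, \emph{$p$-adic Hodge theory for Artin stacks}, Mem. Amer. Math. Soc. (2024).

\bibitem[KR14]{KR} S.~Kudla and M.~Rapoport, \emph{Special cycles on unitary Shimura varieties II: global theory}, J. Reine Angew. Math. 697 (2014).

\bibitem[Lan13]{Lan} K.-W.~Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties}, Princeton Univ. Press, 2013.

\bibitem[Mes72]{Mes} W.~Messing, \emph{The crystals associated to Barsotti--Tate groups: with applications to abelian schemes}, Lecture Notes in Math. 264, Springer, 1972.

\bibitem[MP16]{MP} K.~Madapusi Pera, \emph{Integral canonical models for spin Shimura varieties}, Compos. Math. 152 (2016).

\bibitem[Ohs81]{Ohs} T.~Ohsawa, \emph{A reduction theorem for cohomology groups of very strongly $q$-convex K\"ahler manifolds}, Invent. Math. 63 (1981).

\bibitem[OV07]{OV} A.~Ogus and V.~Vologodsky, \emph{Nonabelian Hodge theory in characteristic $p$}, Publ. Math. IH\'ES 106 (2007).

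\bibitem[RSZ20]{RSZ} M.~Rapoport, B.~Smithling and W.~Zhang, \emph{Arithmetic diagonal cycles on unitary Shimura varieties}, Compos. Math. 156 (2020).

\bibitem[Ter26]{Ter} G.~Terentiuk, \emph{Ogus--Vologodsky equivalence via stacks}, arXiv:2604.04317.

\end{thebibliography}
\end{document}
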